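\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Lem}{Lemma}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\vt{\vartheta}
\def\m{\mathfrak{m}}
\def\B{{\cal B}}
\def\Q{{\cal Q}}
\def\V{{\cal V}}
\def\cL{{\cal L}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\pf{\noindent{\it Proof.}\ }
\newcommand{\sub}[2]{\vskip3mm\noindent{\bf #1.} {\sc #2.}\ }

\begin{document}

\begin{center}
{\Large Absence of absolutely continuous spectrum\\
for potentials of Coulomb decay\\[1mm]
in five and more dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip6mm\noindent
{\it running head}: Coulomb decay and absolutely continuous spectrum

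\vskip2mm\noindent
{\it key words}: Schr\"odinger operator, Coulomb decay, Simon's conjecture, singular continuous spectrum, noisy search

\vskip2mm\noindent
{\it AMS Subject classification (2020)}: Primary 35J10, Secondary 35P25, 47A10, 81Q10.

\begin{abstract}
We prove that in dimension $d\geq5$ a potential of Coulomb decay can remove the absolutely continuous spectrum of the Laplacian from a whole interval. For a generic smooth $V$ with $|V(x)|\leq a/(1+|x|)$, the spectrum of $-\Delta+V$ in $(0,c_da^2)$ is purely singular continuous. If the constant $a$ is replaced by a function that tends to infinity, however slowly, then generically there is no absolutely continuous spectrum at all. The proof constructs a potential of size $C/|x|$ that sorts an arbitrary outgoing wave by its wave number, with resolution of order $1/R$ at distance $R$.
\end{abstract}

\section{Introduction}

The spectrum of $-\Delta+V$ in $(0,\infty)$ is purely absolutely continuous when $V(x)=O(|x|^{-1-\e})$. On the half line much less decay suffices to keep absolutely continuous spectrum at all positive energies: $V\in L^2$ is enough \cite{DK}, as was shown earlier for $V=O(x^{-1/2-\e})$ in \cite{CK}, \cite{Re}. Simon \cite{S2} conjectured the same on $\R^d$ under the condition
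$$\int V(x)^2(1+|x|)^{1-d}dx<\infty,$$
and in \cite[Section 20]{S3} he singled out the potentials of power decay. Positive results have been obtained under further assumptions on the oscillation or on the angular derivatives of $V$; see \cite{Pr} and the surveys \cite{D}, \cite{DeK}. Becker and Yang \cite{BY} have recently disproved the conjecture in its integral form. This paper concerns the borderline of the short range class, namely the potentials with
$$|V(x)|\leq a/(1+|x|).$$
They satisfy Simon's condition with almost a full power of $|x|$ to spare. They can produce embedded eigenvalues \cite{NW}, but on the half line they can do no more \cite{Ki}. We show that for $d\geq5$ they can destroy the absolutely continuous spectrum at all energies below a constant multiple of $a^2$.

A potential of size $C/R$ placed at distance $R$ reflects only a band of wave numbers whose width is of order $1/R$. It can nevertheless act on all energies at once if different bands arrive in different directions, and our main task is to bring this about. The rate at which an angular Fourier mode gains phase along the radius depends both on its order and on the wave number. A weak grating that couples two modes therefore tests the wave number, and the outcomes of the test can be sent in different directions. Under the Coulomb bound only boundedly many such tests fit into a dyadic shell, and each has a fixed probability of error, whereas the number of tests needed is of order $\log R$. Making each test reliable by repetition would cost an unbounded factor in $|x||V(x)|$. We instead keep the waves that have received wrong answers, and arrange the tests as a search that corrects its own errors.

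Several ingredients are borrowed. Selective coupling by thick gratings is classical in optics \cite{Ko}. That a search with backtracking tolerates errors at a bounded cost per step is the principle of noisy binary search \cite{FRPU}. Lenses, of which we use a holographic kind, are the basic device of \cite{BY}. The production of singular spectrum by sparse reflectors goes back to Pearson \cite{Pe}, and the use of Baire category to Simon \cite{S1}.

\section{Notation and Main Results}

We first fix notation and recall the results with which ours are to be compared.

\sub{2.1}{Notation}
Throughout, $d\geq5$ and $n=d-2\geq3$, except in {\bf 2.2}. Potentials are real. We write $H_V=-\Delta+V$, and $\rho_{V,f}$ for the spectral measure of $H_V$ and $f\in L^2(\R^d)$. The symbol $\|\cdot\|$ denotes an $L^2$ norm, $|\cdot|_\infty$ the maximum norm of $\R^n$, and $\chi_Q=|Q|^{-1/2}{\bf 1}_Q$ the normalized indicator of a set $Q$. The letter $C$ stands for constants that depend only on $d$ and on auxiliary constants already fixed in terms of $d$.

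For a bounded positive function $h$ on $\R^d$ that tends to zero at infinity put
$$\V(h)=\{V\in C^\infty(\R^d):\ |V|\leq h\},$$
with the topology of locally uniform convergence of all derivatives. This space is completely metrizable, convergence in it implies uniform convergence, and its compactly supported members are dense. For $V\in\V(h)$ the essential spectrum of $H_V$ is $[0,\infty)$. A property is {\it generic} if it holds on a dense $G_\delta$ set.

\sub{2.2}{Known Results}

\vskip2mm\noindent
{\bf Theorem A} (\cite{Ag}, \cite{Ka}). {\it If $|V(x)|\leq C(1+|x|)^{-1-\e}$ for some $\e>0$, the spectrum of $H_V$ in $(0,\infty)$ is purely absolutely continuous.}

\vskip2mm\noindent
{\bf Theorem B} (\cite{CK}, \cite{Re}, \cite{Ki}). {\it On the half line, if $|V(x)|\leq a/(1+x)$, the absolutely continuous spectrum is $[0,\infty)$ and the singular continuous spectrum is empty.}

\vskip2mm\noindent
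{\bf Theorem C} (\cite{BY}). {\it For $d\geq2$ and $0\leq\sigma<1/3$ there is a smooth bounded $V\geq0$ with $\int|x|^{1-d+\sigma}V^2dx<\infty$ such that the spectrum of $H_V$ in $(0,\infty)$ is pure point.}

\vskip2mm
Of these we use only Theorem A, and only for $V_0\in C_c^\infty$. We also need the following standard facts about such $V_0$. For $f\in C_c^\infty$ the outgoing solution $u=(H_{V_0}-k^2-i0)^{-1}f$ is smooth in $x$ and $k>0$, and as $r=|x|\to\infty$
\begin{equation}\label{far}
u=r^{-(d-1)/2}e^{ikr}\big[A_k(x/r)+O(1/r)\big].
\end{equation}
The expansion in brackets may be differentiated in $x$ and $k$, and
\begin{equation}\label{flux}
k\|A_k\|^2=\Im\langle f,u\rangle=\pi\rho_{V_0,f}'(k^2).
\end{equation}

\sub{2.3}{Absence of Absolutely Continuous Spectrum}

\begin{Thm}\label{main}
Let $d\geq5$. There is a constant $c_d>0$ such that, whenever
$$a:=\liminf_{|x|\to\infty}|x|h(x)\in(0,\infty],$$
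the spectrum of $H_V$ in $(0,c_da^2)$ is purely singular continuous for generic $V\in\V(h)$.
\end{Thm}

\begin{Cor}\label{c1}
Let $d\geq5$. For every $a>0$ there is a smooth $V$ with $|V(x)|\leq a/(1+|x|)$ such that $H_V$ has no absolutely continuous spectrum in $(0,c_da^2)$.
\end{Cor}

\begin{Cor}\label{c2}
Let $d\geq5$. For every positive function $\ell$ with $\ell(r)\to\infty$ as $r\to\infty$ there is a smooth bounded $V$ with $|V(x)|\leq\ell(|x|)/(1+|x|)$ such that $H_V$ has no absolutely continuous spectrum.
\end{Cor}

\noindent{\sc Remark 1.} By Theorem A the power of $|x|$ cannot be raised in either corollary. With $\ell(r)=\log(2+r)$ the integral in Theorem C is finite for every $\sigma<1$. On the other hand Theorem C covers $d=2,3,4$ and gives point spectrum, which our theorem does not. We assert nothing about energies above $c_da^2$. The restriction on $d$ comes from the count (\ref{room}).

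\sub{2.4}{Sorting of an Outgoing Wave}
Theorem \ref{main} rests on the next result. In it $U_k$ is an approximate outgoing solution cut off at distance about $R$, $F_k$ is the term produced by the cut-off, and $e_k$ is the error.

\begin{Thm}\label{sort}
There are constants $\delta_0\in(0,1)$ and $C_*\geq1$, depending only on $d\geq5$, with the following property. Let $V_0,f\in C_c^\infty$ be real, let $I\subset[1,1+\delta_0]$ be a compact interval with
$$\m:=\pi\int_I\rho'_{V_0,f}(k^2)\,dk>0,$$
and let $r_0>0$. Then there exist $R>r_0$, a potential $W\in C_c^\infty(\{|x|>r_0\})$ with $|W|\leq C_*/|x|$, and functions $U_k\in C_c^\infty$ and $F_k,e_k\in L^2$ such that, with $V=V_0+W$,
\begin{equation}\label{eq}
(H_V-k^2)U_k=f-F_k+e_k\qquad(k\in I)
\end{equation}
and the following hold.

{\rm(i)} $\int_I\|U_k\|^2dk\leq C_*R\,\m$ and $\int_I\|F_k\|^2dk\leq C_*\m/R$.

{\rm(ii)} $\eta\int_I\|(H_V-k^2-i\eta)^{-1}e_k\|^2dk\leq\m/16$ for every $\eta>0$.

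{\rm(iii)} There are finitely many disjoint open sets $\Omega_\B\subset\{r_0<|x|<C_*R\}$ and numbers $k_\B$ such that $F_k$ vanishes outside
$$\Omega(k):=\bigcup\{\Omega_\B:\ |k-k_\B|\leq C_*/R\}.$$
\end{Thm}

In Section 3 we deduce Theorem \ref{main} from Theorem \ref{sort}. Section 4 contains the search, formulated for a system of transport equations. In Section 5 it is combined with lenses to sort waves in a model Schr\"odinger system. In Section 6 we realize the model by a scalar potential on $\R^d$ and prove Theorem \ref{sort} by iteration. Two elementary inequalities are proved in the Appendix.

\section{Proof of Theorem \ref{main}}

In this section Theorem \ref{sort} is taken for granted. For an open interval $J$ and $c>0$ we consider the condition
\begin{equation}\label{flat}
|\rho_{V,f}-c\,dE|(J)\leq\e_0c|J|,
\end{equation}
where the left side is the total variation on $J$.

\sub{3.1}{Reflection of the Sorted Wave}

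\begin{Prop}\label{echo}
There is $\e_0=\e_0(d)>0$ with the following property. Let $V_0,f\in C_c^\infty$ be real, $J\subset(1,1+\delta_0)$ and $c>0$. For every $r_0$ there is $W\in C_c^\infty(\{|x|>r_0\})$ with $|W|\leq2C_*/|x|$ such that $V_0+W$ violates {\rm(\ref{flat})}.
\end{Prop}

\pf We may take $c=1$. Suppose that (\ref{flat}) holds for all such $W$ for some $r_0$, and hence for all larger $r_0$. We let $r_0\to\infty$; the spectral measures of all the potentials below then converge weakly to $\rho_{V_0,f}$. The constants $c_1,\eta_1,K_0,\delta$ below depend only on $d$, and $\e_0$ is chosen last.

{\it Step 1.} Let $I$ be the set of $k>0$ for which $k^2$ lies in the closed middle half of $J$. By (\ref{flat}) for $V_0$, the numbers $\m$, $|I|$ and $|J|$ are comparable. Take $V$ from Theorem \ref{sort} and put
$$\eta=\frac1{16C_*R},\qquad u_k=(H_V-k^2-i\eta)^{-1}f,\qquad M_V(k)=\int fu_k\,dx.$$
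Then $\eta\|u_k\|^2=\Im M_V(k)$ is $\pi$ times the Poisson integral of $\rho_{V,f}$. Weak convergence and (\ref{flat}) give, respectively,
\begin{equation}\label{pois}
\int_I\eta\|u_k\|^2dk=\m+o(1),\qquad\int_I(\eta\|u_k\|^2-\pi)^+dk\leq C\e_0|I|+o(1).
\end{equation}
We have $(H_V-k^2)\Im u_k=\eta\Re u_k$ and $\Im u_k=\eta(H_V-k^2+i\eta)^{-1}u_k$. Pairing (\ref{eq}) with $\Im u_k$ therefore yields
$$\eta\|u_k\|^2\leq\|u_k\|_{L^2(\Omega(k))}\|F_k\|+\eta\|u_k\|\Big(\|U_k\|+\|(H_V-k^2-i\eta)^{-1}e_k\|\Big).$$
By (i), (ii) and the Schwarz inequality, the integral of the last term is at most $\m/2+o(1)$. Using (i) once more we obtain
$$\int_I\eta\|u_k\|^2_{L^2(\Omega(k))}dk\geq c_1|I|.$$
By (\ref{pois}), the $k$ with $\eta\|u_k\|^2>4$ contribute at most $c_1|I|/4$ if $\e_0$ is small. Hence the set
$$I^*=\{k\in I:\ \eta\|u_k\|^2\leq4,\ \ \eta\|u_k\|^2_{L^2(\Omega(k))}\geq c_1/4\}$$
has measure at least $c_1|I|/8$.

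{\it Step 2.} Divide $I$ into intervals of length between $\eta_1\eta/2$ and $\eta_1\eta$. Let $I_j$ be those that meet $I^*$, and pick $k_j\in I_j\cap I^*$. By approximating the sign of $\Re u_{k_j}^2$ or of $\Im u_{k_j}^2$, choose a real $w_j\in C_c^\infty(\Omega(k_j))$ with $|w_j|\leq1$ and $\eta|\int w_ju_{k_j}^2|\geq c_1/12$. The resolvent identity gives $\|u_k-u_{k_j}\|\leq4\eta_1\|u_{k_j}\|$ on $I_j$, so for small $\eta_1$
$$\eta\Big|\int w_ju_k^2\,dx\Big|\geq\frac{c_1}{24},\qquad\eta\|u_k\|^2\leq5\qquad(k\in I_j).$$
By (iii) no point lies in more than $K_0=64C_*^2/\eta_1+2$ of the sets $\Omega(k_j)$. Put
$$W'=\frac{\delta\eta}{K_0}\sum_j\pm w_j,\qquad\delta=\frac{c_1}{240K_0}\leq1.$$
Then $|W'|\leq\delta\eta$, and so $|W'|\leq C_*/|x|$. By the second resolvent identity
$$\Big|M_{V+W'}(k)-M_V(k)+\int W'u_k^2\,dx\Big|\leq\eta^{-1}\|W'u_k\|^2\leq5\delta^2\qquad(k\in I_j).$$
For $k\in I_j$, whatever the other signs are, one of the two signs of $w_j$ makes $|\int W'u_k^2|\geq10\delta^2$. Averaging over all signs, we find a choice for which
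\begin{equation}\label{big}
|M_{V+W'}-M_V|\geq5\delta^2\quad\mbox{on a set of measure at least }c_1|I|/16.
\end{equation}

The difference $M_{V+W'}-M_V$ is the Cauchy transform at $k^2+i\eta$ of $\rho_{V+W',f}-\rho_{V,f}$. The part of this measure outside $J$ contributes $o(1)$ uniformly on $I$, by weak convergence and because $\rho_{V_0,f}$ has no atom at the ends of $J$. The part on $J$ has variation at most $2\e_0|J|$. The Cauchy transform on a horizontal line is of weak type $(1,1)$, uniformly in the height. Hence the set in (\ref{big}) has measure at most $C\e_0|I|/\delta^2$, a contradiction for small $\e_0$. \qed

\sub{3.2}{The Category Argument}
Put $c_d=(2C_*)^{-2}$. Let $f$ run over a countable set of real functions in $C_c^\infty$ with dense span, $c$ over the positive rationals, and $J=(E_1,E_2)$ over the rational intervals with $0<E_1<E_2<c_da^2$ and $E_2\leq(1+\delta_0)E_1$. For each triple, the set of $V\in\V(h)$ satisfying (\ref{flat}) is closed, since the variation on an open set is weakly lower semicontinuous.

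This set has no interior. Indeed, let $V_0\in\V(h)$ have compact support. After the dilation that carries $E_1$ to $1$, Proposition \ref{echo} gives perturbations $W$ of $V_0$ that violate (\ref{flat}), are supported arbitrarily far out, and satisfy $|W|\leq2C_*\sqrt{E_1}/|x|$. Since $2C_*\sqrt{E_1}<a$, the potentials $V_0+W$ eventually belong to $\V(h)$, and they converge to $V_0$.

If $H_V$ has absolutely continuous spectrum in $(0,c_da^2)$, then by Lebesgue's differentiation theorem (\ref{flat}) holds for one of our triples. Such $V$ therefore form a meagre set. Finally, in a complete metric space of self-adjoint operators whose convergence implies strong resolvent convergence, the operators without eigenvalues in a given closed set form a $G_\delta$ set \cite{S1}. For compact subsets of $(0,\infty)$ this set is dense in $\V(h)$ by Theorem A. Theorem \ref{main} follows. The corollaries are the cases $h=a/(1+|x|)$ and $h=\min\{\ell(|x|),(1+|x|)^{1/2}\}/(1+|x|)$. \qed

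\section{A Search with Errors}

From now on the letters $a,a'$ denote {\it labels}. Each label carries a number $m_a\in\R$ and a velocity $v_a\in\R^n$. For real parameters $\ka$ and $\mu$ put
\begin{equation}\label{lam}
\la_a=m_a\mu-m_a^2\ka.
\end{equation}
In Section 6, $m_a$ will be the order of an angular mode, while $\ka$ and $\mu$ will measure the deviations of the wave number and of the angular frequency from their nominal values. We study the system
\begin{equation}\label{tr}
i(\partial_t+v_a\cdot\nabla_z)B_a=\sum_{a'}g_{aa'}(t)e^{i(\la_{a'}-\la_a)/t}B_{a'}\qquad(t\geq t_0,\ z\in\R^n).
\end{equation}
The matrix $g$ is smooth and Hermitian, has zero diagonal, and does not depend on $(\ka,\mu)$. At time $t_0$ only one label $o$ is present, with $B_o=B(z-t_0v_o)$ for some $B\in C_c^\infty$.

The Fourier transform of the solution is $\hat B_a(t,p)=e^{-itv_a\cdot p}\gamma_a(t;X)\hat B(p)$, where $X=(p,\ka,\mu)$ and
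\begin{equation}\label{ode}
i\dot\gamma_a=\sum_{a'}g_{aa'}e^{i\varphi_{aa'}(t;X)}\gamma_{a'},\qquad\varphi_{aa'}(t;X)=\frac{\la_{a'}-\la_a}t-t(v_{a'}-v_a)\cdot p.
\end{equation}
Since $\sum_a|\gamma_a|^2=1$, the quantities $\sum_a\|\nabla^lB_a\|^2$ are conserved, and the final values of $|\gamma_a|^2$ define a probability ${\bf P}_X$ on the labels.

\begin{Prop}\label{search}
There is a constant $T=T(n)$ such that the following holds for large $w$. Put $S=\lfloor1.95\log w/\log T\rfloor$, and let $1\leq t_0\leq w^{0.001}$, $|m_o|\leq1$ and $\Gamma_o=\{|y-v_o|_\infty\leq4w/t_0\}$. There are finitely many labels and a matrix $g$, supported in $t_0<t<w^{1.98}$, with the following properties for all $B$ supported in $\{|z|_\infty\leq w\}$.

{\rm(i)} The solution vanishes unless $z/t\in\Gamma_o$. It still satisfies {\rm(\ref{tr})} when $g_{aa'}(t)$ is multiplied by $\zeta_{aa'}(z/t)$, for certain real $\zeta_{aa'}=\zeta_{a'a}\in C_c^\infty(\Gamma_o)$ with
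$$\sum_{a,a'}|g_{aa'}(t)\zeta_{aa'}(y)|\leq C/t.$$

{\rm(ii)} For $t\geq w^{1.98}$ we have $B_a=\tilde B_a(z-tv_a)$, with $\tilde B_a$ supported in $\{|z|_\infty\leq w^{1.004}\}$. The cubes $\{|y-v_a|_\infty\leq w^{-0.98}\}$ are disjoint and lie in $\Gamma_o$.

{\rm(iii)} Each label has an estimate $(\ka_a,\mu_a)$ such that, if $|p|_\infty\leq S/w$ and $|\ka|,|\mu|\leq1$,
$${\bf P}_X\big[\,|\ka-\ka_a|\leq w^{-4.25},\ |\mu-\mu_a|\leq w^{-1.1}\big]\geq1-C/S.$$

{\rm(iv)} $|m_a|\leq w^4$. The number of labels, and the derivatives of $g$ and $\zeta$ of any fixed order, are bounded by a fixed power of $w$.
\end{Prop}

The proof occupies the rest of this section. We choose a small $\e=\e(n)$ first, then a large $T$, and then let $w$ be large. In bounds of the form $C\e$ the constant depends only on $n$. Put $Y=\e^{-2}$ and $Z=T^{11/5}$.

\sub{4.1}{Pulses and Scans}
Fix $g_0\in C_c^\infty(0,1)$ with $g_0\geq0$ and $\int g_0=\pi/2$. A {\it pulse} from $a$ to a new label $a'$ on $[t_1,t_1+\tau]$, where $\tau\leq t_1$, {\it aimed at} the point $X^*=(p^*,\ka^*,\mu^*)$, is the coefficient
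$$g_{aa'}(t)=\tau^{-1}g_0((t-t_1)/\tau)\,e^{-i\varphi_{aa'}(t;X^*)}.$$
A label will never take part in two pulses at once. The total phase in (\ref{ode}) is then $x_1t_1^2/(\tau t)-x_2t/\tau$, where
\begin{equation}\label{x12}
\begin{split}
x_1&=\tau t_1^{-2}(m_{a'}-m_a)\big[(\mu-\mu^*)-(m_{a'}+m_a)(\ka-\ka^*)\big],\\
x_2&=\tau(v_{a'}-v_a)\cdot(p-p^*).
\end{split}
\end{equation}
As $\gamma_{a'}(t_1)=0$, the pulse transfers a fraction $\Pi$ of $|\gamma_a|^2$ to $a'$ and leaves the rest at $a$. Thus ${\bf P}_X$ is the law of the final position of a particle which, at each pulse issuing from its current label, jumps with the corresponding probability $\Pi$.

\begin{Lem}\label{pulse}
$\Pi\geq1-C(|x_1|+|x_2|)$. If $\min(|x_1|,|x_2|)\leq1$, then $\Pi\leq C/(x_1^2+x_2^2)$. The constants are absolute.
\end{Lem}

\pf In the variable $(t-t_1)/\tau\in[0,1]$ the phase has derivative $-x_1t_1^2/t^2-x_2$, and its second derivative is at most $2|x_1|$ in modulus. For a constant phase $\Pi=1$, so the first bound follows from Duhamel's formula. For the second we may suppose that $x:=\max(|x_1|,|x_2|)\geq8$. The derivative of the phase is then at least $x/8$ in modulus, and one integration by parts in the equation for $\gamma_{a'}$ gives $\Pi^{1/2}\leq C/x$. \qed

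\vskip2mm
Let $\xi$ be an affine function of $X$. A {\it scan} of $\xi$ with {\it range} $\varrho$ is a sequence of pulses from one label, one for each integer $j$ with $|j\e|\leq\varrho$. The pulse $j$ is aimed at a point where $\xi=j\e$, and one of $x_1,x_2$ is required to equal $c_j(\xi(X)-j\e)$ with $1/8\leq|c_j|\leq2$. The other is called the {\it noise}. If the particle jumps at the pulse $j$, we call $j\e$ the {\it reading}. The reading is {\it wrong} if $|\xi(X)-j\e|>Y$.

If the noise is at most $\e$ in modulus for every pulse of the scan, Lemma \ref{pulse} gives
\begin{equation}\label{scan}
\begin{split}
&{\bf P}_X[\mbox{there is a wrong reading}]\leq C/(\e Y)=C\e,\\
&{\bf P}_X[\mbox{there is no reading}]\leq C\e\quad\mbox{if }|\xi(X)|\leq\varrho,
\end{split}
\end{equation}
conditionally on the particle being at the scanned label.

\sub{4.2}{One Step of the Search}
A {\it node} consists of a label, with data $(m,v)$, a starting time $t$, an estimate $\hat X=(\hat p,\hat\ka,\hat\mu)$, and positive numbers $b,N,D$. Its {\it box} is the set of $X$ with
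\begin{equation}\label{box}
|p-\hat p|_\infty\leq1/b,\qquad|\ka-\hat\ka|\leq1/N,\qquad|\mu-\hat\mu|\leq(YT^2t/N)^{1/2}.
\end{equation}
The first node has label $o$, time $t_0$, and $\hat X=0$, $b=w/S$, $N=1$, $D=w+Ab$, where $A=A(n,\e)$ is specified below. For any node put
$$M=(4YT^3tZN)^{1/2},\qquad u=T^3t/M.$$
We shall always have $|m|\leq M/2$.

The {\it step} made from a node consists of $n+2$ successive scans. The first is applied to the label of the node, and each label created by one scan receives its own copy of the next.

{\it Scans $l=1,\dots,n$.} We scan $\xi=2Yb(p_l-\hat p_l)$ with range $2Y$, keeping $m$ unchanged. The total number $P_0$ of pulses in all copies of these scans depends only on $n$ and $\e$. Number them by $q=1,\dots,P_0$. Each lasts $t/(2P_0)$, and the $q$-th adds $4Y(P_0+q)b/t$ to the $l$-th coordinate of the velocity. By (\ref{x12}), $c_j=1+q/P_0$ and the noise $x_1$ vanishes. The resulting velocities are distinct points of $v+4Y(b/t)\Z^n$. The $n$ readings determine a new estimate $\hat p'$.

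{\it Scans $n+1$ and $n+2$.} Their pulses last $t/T^3$ and are aimed at points with $p^*=\hat p'$. Scan $n+1$ creates labels with $m_{a'}=M$ and has
$$\xi=\big[(\mu-\hat\mu)-(M+m)(\ka-\hat\ka)\big]/u,\qquad\mbox{range }8YZ.$$
Scan $n+2$ creates labels with $m_{a'}=-M$ and has
$$\xi=(\mu-\hat\mu)/u,\qquad\mbox{range }2YT^{3/5}.$$
The number of labels that these two scans derive from one label of scan $n$ is at most $C(\e)T^{14/5}$. Since $n\geq3$, for large $T$
\begin{equation}\label{room}
C(\e)T^{14/5}<T^{0.95n}-1.
\end{equation}
We may therefore give them the velocity of that label plus distinct non-zero points of $(b/t)(T^{-0.95}\Z^n\cap[0,1]^n)$.

As $14/5<3$, all pulses of the step can be placed one after another in $[t,2t]$, in the order of the scans. For the last two scans $x_1$ then has the required form, with $c_j=(t/t_1)^2(M-m)/M$ and $c_j=-2(t/t_1)^2$ respectively. If none of the first $n$ readings is wrong, then $|p-\hat p'|_\infty\leq1/(2b)$, and the noise satisfies $|x_2|\leq nT^{-3}\leq\e$.

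Put $A=4(8YP_0+1)$. Any two labels $a\neq a'$ of the step, the initial one included, satisfy
\begin{equation}\label{vel}
|v_a-v|_\infty\leq Ab/(4t),\qquad|v_a-v_{a'}|_\infty\geq T^{-0.95}b/t.
\end{equation}

Every label of the step now becomes a new node. Those created by scan $n+2$ are {\it successes}. For them $\hat X'$ is the point at which the $n+2$ functions $\xi$ take the values read, and
$$b'=2b,\qquad N'=ZN,\qquad t'=TtD/b.$$
All the others are {\it failures}. For them $\hat X'=\hat X$ and
$$b'=b/2,\qquad N'=N/Z,\qquad t'=T^3tD/b.$$
In both cases $D'=D+Ab'$. Thus $D\geq Ab$ and $D'\leq3D$ always. Also $M'\geq2M$, so the condition $|m|\leq M/2$ persists.

\begin{Lem}\label{step}
Call a step of the particle {\rm bad} if it is a failure although $X$ lies in the old box, or a success although $X$ lies outside the new box. Given the past, a step is bad with probability at most $C\e$.
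\end{Lem}

\pf We have $(YT^2t/N)^{1/2}=2YT^{3/5}u$ and $M/N=4YZu$. Hence each $\xi(X)$ is within its range if $X$ lies in the old box. If there are $n+2$ readings and none is wrong, then
$$|p-\hat p'|_\infty\leq\frac1{2b},\qquad|\ka-\hat\ka'|\leq\frac{4Yu}M=\frac1{ZN},\qquad|\mu-\hat\mu'|\leq Yu\leq\Big(\frac{YT^3t}{ZN}\Big)^{1/2},$$
so that $X$ lies in the new box, because $t'\geq Tt$. Now apply (\ref{scan}) to the first scan that gives a wrong reading or none. Its noise is at most $\e$. \qed

\sub{4.3}{Correction of Errors}
Fix $X$ as in Proposition \ref{search}(iii); it lies in the first box. Follow the particle through $S$ steps, the step $j$ leading from its node number $j$ to its node number $j+1$.

\begin{Lem}\label{walk}
With probability at least $1-C/S$, the node number $S$ satisfies
$$t_S\leq w^{1.97},\qquad|\ka-\hat\ka|\leq w^{-4.25},\qquad|\mu-\hat\mu|\leq w^{-1.1}.$$
\end{Lem}

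\pf Let the {\it lag} $\ell_j$ be the least integer $\ell\geq0$ such that (\ref{box}) holds at node $j$ when its three right sides are multiplied by $2^\ell$, $Z^\ell$ and $Z^{\ell/2}$. A failure multiplies these sides by at least $2$, $Z$ and $Z^{1/2}$, so that $\ell_{j+1}\leq(\ell_j-1)^+$. A success divides them by at most the same factors, and moves $\hat p$, $\hat\ka$, $\hat\mu$ by at most $1$, $5$, $1$ times the old right sides. Hence a bad success has $\ell_{j+1}\leq\ell_j+2$, while any other success has $\ell_{j+1}=0$. It follows that
\begin{equation}\label{count}
\#\{\mbox{failures}\}\leq2\,\#\{\mbox{bad steps}\}
\end{equation}
in every stretch of steps that starts with lag zero.

Let $L_j$ be the largest $L\in[0,j]$ such that at least $L/12$ of the steps $j-L,\dots,j-1$ are bad. Suppose that at least a quarter of the steps $l,\dots,j-1$ are failures. Let $l'\leq l$ be the last index with $\ell_{l'}=0$. Each of the steps $l',\dots,l-1$ ends with positive lag, so it is a failure or is bad. By (\ref{count}), at least a twelfth of the steps $l',\dots,j-1$ are bad, and hence $j-l\leq L_j$.

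Let $s_j$ be the number of successes minus the number of failures before node $j$. What we have just shown gives $s_l-s_j\leq2L_j-(j-l)/2$ for all $l\leq j$. Since $b_j=2^{s_j}w/S$,
\begin{equation}\label{Db}
D_j/b_j=S2^{-s_j}+A\sum_{l\leq j}2^{s_l-s_j}\leq4^{L_j}(S2^{-j/2}+4A).
\end{equation}

We claim that with probability at least $1-C/S$
\begin{equation}\label{sumL}
L_1+\dots+L_S\leq S/1000.
\end{equation}
The left side is an increasing function of the indicators of the bad steps. By Lemma \ref{step} we may therefore replace these by independent indicators of mean $C\e$. Let $I_{j,L}$ indicate that at least $L/12$ of the steps $j-L,\dots,j-1$ are bad, so that $L_j\leq\sum_{1\leq L\leq j}LI_{j,L}$. The mean of $I_{j,L}$ is at most $\e_1^L$, where $\e_1=2(C\e)^{1/12}$, and $I_{j,L}$ is independent of $I_{j',L}$ if $|j-j'|\geq L$. So $\sum_{j,L}LI_{j,L}$ has mean at most $S\sum L\e_1^L\leq S/2000$ for small $\e$, and standard deviation at most $\sum L(2LS\e_1^L)^{1/2}\leq C\sqrt S$. Chebyshev's inequality proves the claim. This fixes $\e$.

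Assume (\ref{sumL}). There are then at most $S/1000$ bad steps. Hence there are at most $S/500$ failures, $\ell_S\leq S/500$, and $s_S-\ell_S\geq0.994S$. By (\ref{Db}), if $T$ is large in terms of $A$,
$$t_S\leq t_0T^{1.004S}(20A)^Se^{C(\log S)^2}\leq w^{1.97}.$$
Since $N_S=Z^{s_S}$ and $2.2\times1.95\times0.994>4.26$, we get $|\ka-\hat\ka|\leq Z^{\ell_S-s_S}\leq Cw^{-4.26}$ and $|\mu-\hat\mu|\leq C(t_SZ^{\ell_S-s_S})^{1/2}\leq Cw^{-1.14}$. \qed

\sub{4.4}{Proof of Proposition \ref{search}}
We make a step from every node that has fewer than $S$ predecessors and whose time is at most $w^{1.97}$. Each label ends in exactly one terminal node, whose estimate we take as $(\ka_a,\mu_a)$. Lemma \ref{walk} gives (iii).

At every node $w\leq D\leq C2^Sw$ and $D/b\leq CS4^S$. If $T$ is large, it follows that $D\leq w^{1.004}$ and that every node has time at most $w^{1.974}$. In every step $M^2\leq Cw^{1.97}Z^S\leq w^8$. The numbers $b$, $N$ and their reciprocals, the estimates, the points aimed at, and the number of labels are bounded by fixed powers of $w$. This gives (iv), the cut-offs $\zeta$ being as below.

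We claim that at the time $t$ of a node its amplitude is supported in $|z-tv|_\infty\leq D-Ab$. This is true for the first node. If it is true for a given node, then by (\ref{vel}) and finite speed of propagation all amplitudes of its step lie in $|z-t_1v|_\infty\leq D-3Ab/4$ at times $t_1\in[t,2t]$. From time $2t$ until its next step, the amplitude of a label $a$ of the step therefore lies in $|z-t_1v_a|_\infty\leq D=D'-Ab'$. This proves the claim. It also shows that these amplitudes stay in $|z/t_1-v|_\infty\leq D/t$ throughout.

Assign to a node the cube $\Gamma=\{|y-v|_\infty\leq2D/t\}$. For the pulses of its step, let $\zeta_{aa'}$ be a standard cut-off supported in $\Gamma$ and equal to $1$ on the concentric cube of half the size. Inserting it does not affect (\ref{tr}). The cubes of the new nodes have half side $2D'/t'\leq6b/(Tt)$. By (\ref{vel}) they are disjoint and lie in $\Gamma$. The first cube lies in $\Gamma_o$.

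Two steps thus have disjoint cubes unless one descends from the other, and in that case their time intervals are disjoint. So at most one pulse is active at any $(t,y)$, and its size is at most $CT^3/t$. This proves (i). The cubes of the terminal nodes are disjoint and have half side at least $w^{-0.974}$, which proves (ii). \qed

\section{Sorting in a Model System}

For $\Psi=(\Psi_a(t,y))$, $t\geq1$, $y\in\R^n$, and $(\ka,\mu)\in[-1,1]^2$ put
$$(\cL\Psi)_a=i\partial_t\Psi_a+\frac1{2t^2}\Delta_y\Psi_a-\sum_{a'}G_{aa'}(t,y)e^{i(\la_{a'}-\la_a)/t}\Psi_{a'}.$$
Here $\la_a$ is given by (\ref{lam}), and $G$ is Hermitian, has zero diagonal and is independent of $(\ka,\mu)$. We write ${\bf e}_a$ for the unit vector of the label $a$.

\begin{Prop}\label{model}
There is $K=K(n)$ such that the following holds for large $w$. Let $Q$ be an open cube centred at the origin with side in $[w,2w]$, let $|m_0|\leq1$ and $w^{-2}\leq\alpha\leq w^{-1.02}$, and put $t_*=w^{4.1}$. There are labels, among them a label $0$ carrying $m_0$, and smooth $G$ and $\Psi=\Psi(t,y;\ka,\mu)$, defined for $1\leq t\leq2t_*$ and compactly supported in $y\in Q$, such that for all $(\ka,\mu)\in[-1,1]^2$:

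{\rm(a)} $\sum|G_{aa'}|\leq C/t$, and $G=0$ unless $2<t<t_*$.

{\rm(b)} $|m_a|\leq w^4$. The number of labels, and the derivatives of $G$ and $\Psi$ in $(t,y,\ka)$ of orders $0$ to $3$, are bounded by $w^K$.

{\rm(c)} $\|\Psi(t)\|\leq1$ and $\|\cL\Psi(t)\|\leq w^{-0.01}/t$.

{\rm(d)} $\|\Psi(t)-\chi_Q{\bf e}_0\|\leq C(\log w)^{-1/2}$ for $1\leq t\leq2$.

{\rm(e)} For $t_*\leq t\leq2t_*$,
$$\Big\|\Psi(t)-\sum_{Q'}c_{Q'}(\ka,\mu)\chi_{Q'}{\bf e}_{a(Q')}\Big\|\leq C(\log w)^{-1/2}.$$
Here the $Q'$ are disjoint open cubes of side $\alpha$ in $Q$, and neither they nor the labels $a(Q')$ depend on $(\ka,\mu)$. The $c_{Q'}$ are smooth, $\sum|c_{Q'}|^2\leq1$ and $\sum|\partial_\ka c_{Q'}|^2\leq w^{2K}$. Each $c_{Q'}$ is supported in a rectangle of sides $w^{-4.21}$ in $\ka$ and $w^{-1}$ in $\mu$.
\end{Prop}

The point is that the exponent $4.21$ of the gain in resolution exceeds the exponent $4.1$ of the time spent. The link with Section 4 is the substitution
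\begin{equation}\label{pc}
\Psi_a(t,y)=t^{n/2}e^{-it|y-v_a|^2/2}B_a(t,ty).
\end{equation}
It is unitary, and it turns $i\partial_t+(2t^2)^{-1}\Delta_y$ into $i(\partial_t+v_a\cdot\nabla_z)+\frac12\Delta_z$. We first convert nearly all of $\chi_Q$ into waves of this form with slowly varying $B_a$.

\sub{5.1}{Lenses}
On $[1,2]\times(-\frac12,\frac12)^n$ consider
\begin{equation}\label{lens}
i\partial_tF=g_1F',\qquad i\Big(\partial_t-\frac yt\cdot\nabla-\frac n{2t}\Big)F'=g_1F,\qquad F'(1)=0,
\end{equation}
where $0\leq g_1\in C_c^\infty((1,2)\times(-\frac14,\frac14)^n)$ and $F'$ vanishes outside $(-\frac14,\frac14)^n$. The sum $\|F\|^2+\|F'\|^2$ is conserved, and $F$ does not change near the boundary. By Gronwall's inequality the maps $F(1)\mapsto F(t),F'(t)$ are bounded in each Sobolev space $H^l$.

We fix $g_1\not\equiv0$ so small that for $F(1)=1$ the first term of the iteration series for $F'(2)$ dominates the rest. Then $F'(2)\neq0$, so $\varrho_1:=\|F(2)\|<1$. For general data the Poincar\'e inequality gives
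\begin{equation}\label{contr}
\|F(2)\|\leq\varrho_1\|F(1)\|+C\|\nabla F(1)\|.
\end{equation}

Let $S$ be as in Proposition \ref{search}, so that $S$ is comparable to $\log w$. Let $\Lambda\in\{S,S+1\}$ be odd and $j_0=\lfloor\sqrt S\rfloor$. Note that $\Lambda^{j_0+2}=w^{o(1)}$. Subdivide $Q$ repeatedly into $\Lambda^n$ equal cubes, and let $\alpha_j$ be the side in generation $j$.

Let $F_1$ be $\chi_Q$ times a standard cut-off that vanishes within distance $\alpha_1$ of $\partial Q$ and equals $1$ beyond distance $2\alpha_1$. Then
\begin{equation}\label{edge}
\|F_1-\chi_Q\|\leq CS^{-1/2}.
\end{equation}
Call a cube of generation $2$ {\it active} if it lies at distance at least $\alpha_1$ from $\partial Q$. The active cubes of generation $j+1$ are the subcubes of the active cubes of generation $j$ other than the central ones. Let $E_j$ be the union of the active cubes of generation $j$.

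Start with $\Psi_0=F_1$. For $2\leq j\leq j_0$ and each active cube of generation $j$ introduce a label $o$, with $m_o=m_0$ and with $v_o$ the centre of the cube, and put
$$G_{o0}=\Lambda^{-j}g_1\big(t/\Lambda^j,(y-v_o)/\alpha_j\big)e^{-it|y-v_o|^2/2}.$$
These coefficients have disjoint supports and are bounded by $C/t$. For $\Lambda^j\leq t\leq2\Lambda^j$ let $\Psi_0$ and $e^{it|y-v_o|^2/2}\Psi_o$ solve the rescaled system (\ref{lens}) in each such cube. At all other times keep $\Psi_0$ constant. Write $F_j$ for $\Psi_0$ after the $j$-th generation.

For $t\geq2\Lambda^j$ continue $\Psi_o$ in the form (\ref{pc}) with $B_o=B^o(z-tv_o)$. Since $\Lambda^j\alpha_j$ is the side of $Q$, the profile $B^o$ is supported in $\{|z|_\infty\leq w\}$. Nothing so far depends on $(\ka,\mu)$.

\begin{Lem}\label{coll}
For each fixed $l$ and large $w$,
$$\alpha_j^l\|\nabla^lF_j\|\leq C_l,\qquad\sum_o\|\nabla^lB^o\|^2\leq C_lj_0w^{-2l},$$
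and the same bounds hold while the lenses act. Moreover $\|F_{j_0}\|\leq CS^{-1/2}$.
\end{Lem}

\pf Put $X_j=\sum_{1\leq l'\leq l}\alpha_j^{l'}\|\nabla^{l'}F_j\|$. Boundedness in $H^l$ gives $X_j\leq C_l(1+X_{j-1}/\Lambda)$, so $X_j$ is bounded. For the same reason each generation contributes at most $C_lw^{-2l}$ to the second sum.

By (\ref{contr}), $\|F_j\|_{L^2(E_j)}\leq\varrho_1\|F_{j-1}\|_{L^2(E_j)}+C/\Lambda$. The set $E_j\setminus E_{j+1}$ occupies the fraction $\Lambda^{-n}$ of each active cube. By the H\"older and Sobolev inequalities the norm of $F_j$ on it is at most $C/\Lambda$, and later lenses do not act there. Hence $\|F_{j_0}\|\leq\varrho_1^{j_0-1}+Cj_0/\Lambda\leq CS^{-1/2}$. \qed

\sub{5.2}{Proof of Proposition \ref{model}}

{\it Step 1.} Apply Proposition \ref{search} to each label $o$, with $B=B^o$ and $t_0=\Lambda^{j_0+2}$. The cube $\Gamma_o$ lies in the central subcube of the cube of $o$, so the $\Gamma_o$ are disjoint. For the labels of these searches define $\Psi_a$ by (\ref{pc}), and put
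$$G_{aa'}=g_{aa'}(t)\zeta_{aa'}(y)e^{-it(|y-v_a|^2-|y-v_{a'}|^2)/2}.$$
Then (a) holds, and (d) follows from (\ref{edge}).

So far $\cL\Psi$ consists only of the terms $(2t^2)^{-1}\Delta_y\Psi_0$ and, through (\ref{pc}), $\frac12\Delta_zB_a$. By Lemma \ref{coll} and the conservation laws for (\ref{tr}), their norms are at most $t^{-2}w^{-2+o(1)}$ and $w^{-2+o(1)}$. This suffices for (c) up to time $2t_e$, where $t_e=w^{1.98}$.

{\it Step 2.} Take a smooth function $\tau(t)$ with $\tau=0$ for $t\leq t_e$, $0\leq\tau'\leq1$, and $\tau'=1$ for $t\geq2t_e$. For $a\neq0$ replace $B_a$ by $e^{i\tau(t)\Delta/2}B_a$. The second residual term is then multiplied by $1-\tau'$, so it vanishes for $t\geq2t_e$.

We have $ze^{i\tau\Delta/2}=e^{i\tau\Delta/2}(z-i\tau\nabla)$. Hence for $t\geq t_e$
$$\|\nabla_y\Psi_a\|=\|(z+i(t-\tau)\nabla)\tilde B_a\|,\qquad\|(y-v_a)\Psi_a\|=t^{-1}\|(z-i\tau\nabla)\tilde B_a\|.$$
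As $0\leq t-\tau\leq2t_e$, Proposition \ref{search}(ii) and Lemma \ref{coll} give
\begin{equation}\label{mom}
\sum_{a\neq0}\|\nabla_y\Psi_a(t)\|^2\leq Cw^{2.008},\qquad\sum_{a\neq0}\|(y-v_a)\Psi_a(t_*)\|^2\leq w^{-2+o(1)}.
\end{equation}

{\it Step 3.} For each $a\neq0$ take the cubes $Q'$ of a grid of mesh $\alpha$ that lie in $\{|y-v_a|_\infty\leq w^{-0.98}\}$, and put $a(Q')=a$. Let $\omega_a(\ka,\mu)$ be a standard cut-off, equal to $1$ on the rectangle in Proposition \ref{search}(iii) and supported in its double. Define
$$c_{Q'}=\omega_a\int\chi_{Q'}\Psi_a(t_*)\,dy.$$
The difference in (e) is the sum of the following five parts.

The component $\Psi_0$ has norm at most $CS^{-1/2}$. The others evolve freely after $t_*$, so by (\ref{mom}) they change by at most $Cw^{1.004}t_*^{-1/2}$ on $[t_*,2t_*]$. At time $t_*$ their part outside their own cubes $Q'$ has norm at most $w^{0.98-1+o(1)}$, again by (\ref{mom}). Replacing them by their means on these cubes costs at most $C\alpha w^{1.004}$. Finally, by Plancherel's theorem and Proposition \ref{search}(iii),
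$$\sum_{a\neq0}(1-\omega_a)^2\|\Psi_a\|^2\leq\frac CS+\sum_o\int_{|p|_\infty>S/w}|\hat B^o|^2dp\leq\frac CS+\frac{Cj_0}{S^2}.$$
This proves the estimate in (e).

{\it Step 4.} Multiply $\Psi$ by a standard cut-off that is supported in $Q$ and equals $1$ at distance at least $\alpha_1/2$ from $\partial Q$. This changes nothing for $t\leq t_e$ and does not increase the difference in (e). By (\ref{mom}) it adds at most $t^{-2}w^{0.004+o(1)}$ to $\|\cL\Psi\|$ for $t\geq t_e$. All the operations used preserve or decrease $\|\Psi\|$, so (c) holds.

It remains to verify (b). Since (\ref{ode}) is unitary, Duhamel's formula and Proposition \ref{search}(iv) bound each derivative of $\gamma_a$ in $(t,\ka)$ by a fixed power of $w(1+|p|)$. Lemma \ref{coll} and the Sobolev inequality now give (b), and with it the bound on $\partial_\ka c_{Q'}$. \qed

\section{Proof of Theorem \ref{sort}}

\sub{6.1}{Coordinates and Beams}
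After choosing an axis in $\R^d$ write $x=r(\sin\vt,\omega\cos\vt)$, with $|\vt|<\pi/2$ and $\omega$ in the unit sphere $S^n$. Put
$$\sigma=\sigma(\vt)=\int_0^\vt\frac{d\vt'}{\cos\vt'},\qquad s=r\cos^2\vt.$$
The Euclidean metric is $dr^2+r^2\cos^2\vt\,(d\sigma^2+d\omega^2)$.

Let $\sigma_0=\sigma_0(d)$ be a large number, to be fixed in {\bf 6.3}. We work in the belt $|\sigma|<\sigma_0+2$, where $s$ and $r$ are comparable. Take cut-offs $\beta(\sigma)$ and $\tilde\beta(\sigma)$ supported in the belt, with $\beta=1$ for $|\sigma|\leq\sigma_0$ and $\tilde\beta=1$ on the support of $\beta$. For a function $u$ on the belt put
$$|u|_s^2=\iint|u|^2(r\cos\vt)^{d-1}d\sigma\,d\omega\qquad(s\mbox{ fixed}).$$
Then $\|u\|^2$ is comparable to $\int|u|_s^2ds$.

For $1\leq k\leq2$ and small $|m|/s$, let $\phi(k,m)$ be the critical value near $\vt'=\vt$ of the function
$$\vt'\mapsto kr\cos(\vt-\vt')+m\sigma(\vt').$$
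Its gradient in $x$ is $k\xi$, where $\xi=\xi(\vt,m/ks)$ is the unit vector of the meridian plane whose latitude is the critical point. In particular $|\nabla\phi|=k$. The vector $\partial_q\xi(\vt,q)$ has length $\cos\vt$ at $q=0$. Taylor expansion gives
\begin{equation}\label{phi}
\phi(k,m)=kr+m\sigma+\frac{m^2}{2ks}+ks\,\Xi\Big(\sigma,\frac m{ks}\Big),
\end{equation}
where $\Xi$ is smooth and $\Xi(\sigma,q)=O(q^3)$.

These waves are almost orthogonal. If $m$ runs over a set with gaps at least $\pi/(\sigma_0+2)$ on which $|m|/s$ is small, and the $b_m(\sigma)$ are supported in the support of $\beta$, then for fixed $s$
\begin{equation}\label{bessel}
\int\Big|\sum_mb_me^{i\phi(k,m)}\Big|^2d\sigma\leq C\sum_m\|b_m\|^2_{C^2}
\end{equation}
(see Appendix (A)).

Let $\theta=\theta(d)\leq1/500$ be a small number, to be fixed in {\bf 6.2}. To a pair $(R,N)$ we attach
\begin{equation}\label{type}
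P=R/N,\qquad w=\min(N,P)^\theta,\qquad R'=Rw^{4.1},\qquad N'=Nw^{4.2}.
\end{equation}
The corresponding quantities for $(R',N')$ satisfy $P'=Pw^{-0.1}$ and $w^{0.99}\leq w'\leq w^{1.01}$.

A {\it beam of type} $(R,N)$ is a family of functions
$$\B_k=(r\cos\vt)^{-(d-1)/2}\beta(\sigma)\chi_\Q(\omega)\sum_\nu c(k,\nu)e^{i\phi(k,\hat m+\nu-\hat\nu)}\qquad(k\in I)$$
with the following data. The {\it cell} $\Q\subset S^n$ is the image, under the exponential map at some point, of an open cube of side $w/\sqrt R$ centred at the origin. The index $\nu$ runs over a finite subset of $\frac\pi{\sigma_0+2}\Z$, and $|\hat m|\leq\sqrt{RN}$. The amplitude $c$ is smooth in $k\in I$ and vanishes unless
$$|k-\hat k|\leq1/N,\qquad|\nu-\hat\nu|\leq\sqrt P,$$
where $\hat k\in I$ and $\hat\nu\in\R$. We write $|c|$ for the $\ell^2$ norm in $\nu$.

Fix a smooth function $\kappa_0$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and put ${\cal D}_R=-2ik\,\partial_r[\kappa_0(s/R)]$. This function is supported in $R\leq s\leq2R$ and is bounded by $C/R$.

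\sub{6.2}{Realization of the Model}

\begin{Lem}\label{real}
If $\theta$ is small and $\min(N,P)$ is large, then for every beam $\B$ of type $(R,N)$ there are beams $\B'$ of type $(R',N')$ with disjoint cells contained in $\Q$, a potential $W\in C_c^\infty$ with $|W|\leq C/|x|$, and functions $u_k\in C_c^\infty$ such that
\begin{equation}\label{tele}
(H_W-k^2)u_k={\cal D}_R\B_k-{\cal D}_{R'}\sum_{\B'}\B'_k+e_k.
\end{equation}
The functions $W$, $u_k$, $e_k$ vanish outside the part of the belt where $\omega\in\Q$ and $R\leq s\leq2R'$, and $W=0$ unless $2R<s<R'$. With a constant $K'\leq\theta^{-1}-1$,
\begin{gather}
|u_k|_s\leq C|c|,\qquad s|e_k|_s\leq C\e(s)|c|,\qquad s|\partial_k(e^{-ikr}e_k)|_s\leq C|\partial_kc|+Nw^{K'}|c|,\label{err}\\
\sum_{\B'}|c'|^2\leq|c|^2,\qquad\Big(\sum_{\B'}|\partial_kc'|^2\Big)^{1/2}\leq|\partial_kc|+Nw^{K'}|c|.\label{amp}
\end{gather}
Here $\e(s)=w^{-0.01}$ for $2R<s<R'$, and $\e(s)=(\log w)^{-1/2}$ otherwise.
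\end{Lem}

\pf We write $X\lesssim X'$ if $|X|\leq w^{K'}X'$ for a constant $K'$ that depends on $d$ but not on $\theta$. Put
$$\delta=N^{-1/4}+P^{-1/2}\leq2w^{-1/(4\theta)}.$$
For small $\theta$, each of the finitely many quantities below that is $\lesssim\delta$ is at most $w^{-10}$.

{\it Step 1: the potential.} Introduce the variables
$$t=\frac sR,\qquad y=(\hat kR)^{1/2}\exp^{-1}\omega,\qquad\ka=\frac{N(k-\hat k)}{2\hat k},\qquad\mu=\frac{\nu-\hat\nu}{(\hat kP)^{1/2}}.$$
The cell becomes a cube $Q$ of side $w\hat k^{1/2}$, and $|\ka|,|\mu|\leq1$ on the support of $c$. Apply Proposition \ref{model} with
$$m_0=\hat m(\hat kRN)^{-1/2},\qquad\alpha=(1+w^{-1})\hat k^{1/2}w'w^{-2.05}.$$
Choose, one label at a time, numbers $\e_a\lesssim N^{-1/4}$ with $\e_0=0$ such that the $m_a+\e_a$ are at mutual distances at least $N^{-1/4}$. Put
$$\bar m_a=(\hat kRN)^{1/2}(m_a+\e_a),\qquad\phi_a=\phi(\hat k,\bar m_a),\qquad\psi_a=\phi(k,\bar m_a+\nu-\hat\nu).$$
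Then $\bar m_a/s\lesssim P^{-1/2}$, and the gaps between the $\bar m_a$ are at least $R^{1/2}N^{1/4}$, which is much larger than $\sqrt P$. So (\ref{bessel}) applies to sums over all pairs $(a,\nu)$. Define
$$W=\frac{2\hat k\cos^2\vt}R\,\tilde\beta(\sigma)\sum_{a,a'}G_{aa'}(t,y)e^{i(\phi_a-\phi_{a'})}.$$
This function is real, and $|W|\leq C\cos^2\vt/s=C/r$ by (a).

{\it Step 2: resonant terms.} Fix $(k,\nu)$ in the support of $c$, and put
$$u^0=\varpi\beta\sum_ae^{i\psi_a}\Psi_a(t,y;\ka,\mu),\qquad\varpi=(\hat kR)^{n/4}(r\cos\vt)^{-(d-1)/2}.$$
Call a term {\it negligible} if it has the form $\varpi e^{i\psi_a}b_1b_2$, where $b_1$ is bounded and independent of $(k,\nu)$, and $b_2$ and its first two $\sigma$-derivatives at fixed $(t,y)$ are $\lesssim\delta/R$.

By (\ref{phi}), $\nabla\psi_a-k\nabla r$ lies in the meridian plane and is $\lesssim P^{-1/2}$, while $\Delta\psi_a-k(d-1)/r\lesssim P^{-1/2}/R$. The Laplacian of $S^n$ differs from $\hat kR\Delta_y$ by an operator in $y$ with coefficients $\lesssim1$. Second derivatives of the amplitudes in the meridian plane contribute $\lesssim R^{-2}$. These bounds persist under $\sigma$-differentiation. Since $|\nabla\psi_a|=k$ and $|k-\hat k|\leq1/N$, we obtain, up to negligible terms,
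\begin{equation}\label{par}
(\Delta+k^2)u^0=\frac{2\hat k\cos^2\vt}R\,\varpi\beta\sum_ae^{i\psi_a}\Big(i\partial_t+\frac1{2t^2}\Delta_y\Big)\Psi_a.
\end{equation}

The last term of (\ref{phi}) has $m$-derivative $\lesssim P^{-1}$ and $k$-derivative $\lesssim RP^{-3/2}$. Expanding the term $m^2/2ks$, and using $(\nu-\hat\nu)^2/s\leq1/N$, we find
$$\psi_a-\phi_a-(k-\hat k)r-(\nu-\hat\nu)\sigma-\la_a/t\lesssim\delta,$$
again with two $\sigma$-derivatives. Hence the phase $\phi_a-\phi_{a'}+\psi_{a'}$ differs from $\psi_a+(\la_{a'}-\la_a)/t$ by a quantity $\lesssim\delta$. The terms of $Wu^0$ that contain $G_{aa'}\Psi_{a'}$ therefore combine with (\ref{par}) and give
\begin{equation}\label{res}
(H_W-k^2)u^0=-\frac{2\hat k\cos^2\vt}R\,\varpi\beta\sum_ae^{i\psi_a}(\cL\Psi)_a+\sum\varpi e^{i\psi}b
\end{equation}
up to negligible terms. The last sum is over the triples with $a\neq a'$ and $a''\neq a'$, and in it
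$$\psi=\psi_{a''}+\phi_a-\phi_{a'},\qquad b=2\hat kR^{-1}\cos^2\vt\,\beta\,G_{aa'}\Psi_{a''}.$$

{\it Step 3: non-resonant terms.} Let $\xi,\xi',\xi''$ be the unit vectors along the gradients of $\phi_a,\phi_{a'},\psi_{a''}$. Then
$$\Theta:=|\nabla\psi|^2-k^2=2k\hat k\,(\xi''-\xi')\cdot(\xi-\xi')+\hat k(\hat k-k)|\xi-\xi'|^2.$$
We have $\xi-\xi'=q_1\eta_1/s$ and $\xi''-\xi'=q_2\eta_2/s$, where
$$q_1=\frac{\bar m_a-\bar m_{a'}}{\hat k},\qquad q_2=\frac{\bar m_{a''}+\nu-\hat\nu}k-\frac{\bar m_{a'}}{\hat k}.$$
The vectors $\eta_1,\eta_2$ are averages of $\partial_q\xi$. They are close to $\partial_q\xi(\vt,0)$ and have bounded derivatives in $(\sigma,t)$.

Both $|q_1|$ and $|q_2|$ are at least $\frac14R^{1/2}N^{1/4}$ and are $\lesssim(RN)^{1/2}$. So the ratio of the second term of $\Theta$ to the first is $\lesssim N^{-3/4}$, and $1/\Theta$ is $\lesssim RN^{-1/2}$ together with its derivatives in $(\sigma,t)$. Consequently $b/\Theta\lesssim N^{-1/2}$, with all the derivatives in $(t,\sigma,y)$ that we use.

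It follows that $(H_W-k^2)(\varpi e^{i\psi}b/\Theta)$ equals $\varpi e^{i\psi}b$ plus negligible terms. Indeed, each of the other terms contains either $\Delta\psi$, or $W$, or a derivative of the amplitude in the meridian plane, or $r^{-2}$ times the Laplacian of $S^n$, and each of these supplies a factor $\lesssim1/R$. Thus
$$u^1=u^0-\sum\varpi e^{i\psi}b/\Theta$$
satisfies (\ref{res}) without its last sum.

{\it Step 4: cutting off.} Put
$$u_k=\big[\kappa_0(s/R)-\kappa_0(s/R')\big]\sum_\nu c(k,\nu)u^1.$$
Where the cut-off varies we have $G=0$ and $u^1=u^0$. Its commutator with $-\Delta$ produces $({\cal D}_R-{\cal D}_{R'})u^0$ and negligible terms.

There are $\lesssim1$ negligible terms. We sum each of them over $\nu$ by (\ref{bessel}) and integrate over $Q$, whose volume is $\lesssim1$. Their total contribution to $s|e_k|_s$ is $\lesssim\delta|c|$, hence at most $w^{-1}|c|$. By (\ref{bessel}) and (c), the term with $\cL\Psi$ contributes at most $Cw^{-0.01}|c|$, and $|u_k|_s\leq C|c|$. By (\ref{bessel}) and (d), on $R\leq s\leq2R$ we may replace $\sum_\nu c\,u^0$ by $\B_k$ at the cost $C(\log w)^{-1/2}|c|$.

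On $R'\leq s\leq2R'$ we use (e) in the same way. Within $\Q$, a change between exponential charts has derivative within $Cw/\sqrt R\leq w^{-2}$ of an isometry. By the choice of $\alpha$, the image of each $Q'$ therefore contains a cell $\Q'$ of side $w'/\sqrt{R'}$ that fills all but a fraction $C/w$ of it. We give this cell the amplitude $c'=c\,c_{Q'}$, discarding it if $c'\equiv0$. We take for $(\hat k',\hat\nu')$ any point where $c'\neq0$, and put $\hat m'=\bar m_{a(Q')}+\hat\nu'-\hat\nu$. On the support of $c'$
$$|k-\hat k'|\leq\frac{4w^{-4.21}}N\leq\frac1{N'},\qquad|\nu-\hat\nu'|\leq\frac{2\sqrt P}w\leq\sqrt{P'},$$
and $|\hat m'|\leq2w^4\sqrt{RN}\leq\sqrt{R'N'}$. These data thus define beams of type $(R',N')$. We have proved (\ref{tele}) and the first two bounds in (\ref{err}), and (\ref{amp}) follows from (e).

Finally we differentiate the terms of $e^{-ikr}e_k$ in $k$. If the derivative falls on $c$, the preceding estimate applies with $\partial_kc$ in place of $c$. Otherwise we use $\partial_k(\psi_a-kr)\lesssim N$, $\partial_k\ka\leq N$, $\partial_kq_2/q_2\lesssim N$, and the bounds on $\ka$-derivatives in (b) and (e). By (\ref{bessel}) these terms contribute $\lesssim N|c|$, which is the third bound in (\ref{err}). \qed

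\sub{6.3}{Iteration and Completion of the Proof}
Write $\|e\|_I^2=\int_I\|e_k\|^2dk$. For any self-adjoint $H$, any $\eta>0$ and any $L\geq1/|I|$,
\begin{equation}\label{avg}
\Big(\eta\int_I\|(H-k^2-i\eta)^{-1}e_k\|^2dk\Big)^{1/2}\leq C_0\big(L^{1/2}\|e\|_I+L^{-1/2}\|\partial_ke\|_I\big)
\end{equation}
with an absolute constant $C_0$ (see Appendix (B)). We call the supremum of the left side over $H$ and $\eta$ the {\it cost} of $e$. It is subadditive, and we must keep the total cost below $\frac14\sqrt\m$.

We choose $\sigma_0$ and then $N_0=1/\delta_0$, both depending only on $d$. After that the data of Theorem \ref{sort} are given, and $R_0>r_0$ is taken large in terms of them.

{\it Step 1: the first beams.} Let $u$ be the outgoing solution in (\ref{far}). By (\ref{flux}), $\int_I\|A_k\|^2dk\leq\m$. Let $\e_2$ be the relative area of the two polar caps $|\sigma|>\sigma_0$. By averaging over rotations we choose the axis so that the caps contribute at most $\e_2\m$ to this integral. Put
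$$U^{\rm in}_k=\big[1-(1-\beta)\kappa_0(r/R_0)-\beta\kappa_0(s/R_0)\big]u.$$
The bracket is a fixed function of $x/R_0$ of class $C_c^\infty$. It equals $1$ for $r\leq R_0$ and vanishes for $s\geq2R_0$. By (\ref{far}),
$$(H_{V_0}-k^2)U^{\rm in}_k=f-{\cal D}_{R_0}\beta u+2ik(1-\beta)R_0^{-1}\kappa_0'(r/R_0)u$$
up to a term whose cost tends to zero as $R_0\to\infty$. By (\ref{avg}) with $L=R_0$, the cost of the last displayed term is at most $C_1(\e_2\m)^{1/2}+o(1)$, where $C_1$ does not depend on $\sigma_0$. We fix $\sigma_0$ so that $C_1\e_2^{1/2}\leq1/16$.

Expand $(\cos\vt)^{(d-1)/2}A_k$ in a Fourier series in $\sigma\in[-\sigma_0-2,\sigma_0+2]$ and keep a large finite number of terms. For large $R_0$ the number $w$ attached to $(R_0,N_0)$ is $N_0^\theta$, so the side of the cells tends to zero. Cover all of $S^n$ but a set of measure $o(1)$ by disjoint cells, and replace the Fourier coefficients by their means on each cell. For fixed $\nu$ we have $\phi(k,\nu)=kr+\nu\sigma+O(1/R_0)$.

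In this way we obtain beams of type $(R_0,N_0)$, with $\hat m=\hat\nu=0$ and any $\hat k\in I$, such that the cost of ${\cal D}_{R_0}(\beta u-\sum\B_k)$ is as small as we please. Hence
\begin{equation}\label{start}
(H_{V_0}-k^2)U^{\rm in}_k=f-{\cal D}_{R_0}\sum\B_k+e_k^{\rm in},
\end{equation}
where $e^{\rm in}$ has cost at most $\frac18\sqrt\m$. Let $c^{(0)}$ be the collection of the amplitudes of these beams, normed in $\ell^2$ over beams and indices. Then $\|c^{(0)}\|_I^2\leq\m$, and $\|\partial_kc^{(0)}\|_I$ is bounded independently of $R_0$.

{\it Step 2: iteration.} Define $(R_{j+1},N_{j+1})=(R_j',N_j')$ by (\ref{type}), and stop at the first index $j_*$ with $P_{j_*}\leq N_0$. The $N_j$ increase and the $P_j$ decrease. As long as $N_j\leq P_j$ we have $\log N_{j+1}=(1+4.2\theta)\log N_j$, and afterwards $\log P_{j+1}=(1-0.1\theta)\log P_j$. Hence $j_*$ is finite, $P_{j_*}\geq N_0^{1/2}$, and by summing two geometric series
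\begin{equation}\label{geo}
\sum_{j<j_*}(\log w_j)^{-1/2}\leq C(\log N_0)^{-1/2}.
\end{equation}
This bound does not depend on $R_0$.

For $j=0,\dots,j_*-1$ in turn, apply Lemma \ref{real} to every beam of generation $j$. Let $W$ be the sum of all the potentials obtained, and let $U_k$ be $U_k^{\rm in}$ plus the sum of all the functions $u_k$. Beams of one generation have disjoint cells. The potentials of generation $j$ live in $2R_j<s<R_{j+1}$, where $U_k^{\rm in}$ and the waves of the other generations vanish. So $|W|\leq C/|x|$, and each wave meets only its own potential.

The identities (\ref{start}) and (\ref{tele}) now add up to (\ref{eq}), with $R=R_{j_*}$ and $F_k={\cal D}_R\sum\B_k$, the sum being over the beams of generation $j_*$. Property (i) follows from (\ref{far}), (\ref{err}), (\ref{amp}) and (\ref{bessel}). For (iii), let $\Omega_\B$ be the part of the belt where $R<s<2R$ and $\omega$ lies in the cell of $\B$, and let $k_\B=\hat k$. The amplitude of $\B$ vanishes unless $|k-k_\B|\leq1/N_{j_*}\leq N_0/R$, as required.

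{\it Step 3: the errors.} Let $c^{(j)}$ collect the amplitudes of generation $j$. By (\ref{amp}), $\|c^{(j)}\|_I\leq\sqrt\m$ and
$$\|\partial_kc^{(j)}\|_I\leq\|\partial_kc^{(0)}\|_I+\sqrt\m\sum_{l<j}N_lw_l^{K'}.$$
As the cells are disjoint, (\ref{err}) holds for the total error of generation $j$, with $c^{(j)}$ in place of $c$. Split this error into the two end layers and $O(\log w_j)$ pieces on which $L\leq s\leq2L$, and apply (\ref{avg}) to each. The derivative of $e^{ikr}$ gives a factor at most $CL$. Hence the cost of generation $j$ is at most
$$C(\log w_j)^{-1/2}\sqrt\m+CR_j^{-1}\big(\|\partial_kc^{(j)}\|_I+N_jw_j^{K'}\sqrt\m\big).$$
We have $R_{j+1}\geq2R_j$ and $N_jw_j^{K'}/R_j=w_j^{K'}/P_j\leq1/w_j$. By (\ref{geo}), the sum of these costs is therefore at most
$$C(\log N_0)^{-1/2}\sqrt\m+CR_0^{-1}\|\partial_kc^{(0)}\|_I.$$
Here $C$ does not depend on $N_0$. We fix $N_0$ so large that Lemma \ref{real} applies and the first term is at most $\sqrt\m/16$. For large $R_0$ so is the second. This proves (ii), and the proof of Theorem \ref{sort} is complete. \qed

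\section{Appendix}

(A) We prove (\ref{bessel}). By (\ref{phi}), for fixed $s$ and $m\neq m'$, the function $[\phi(k,m)-\phi(k,m')]/(m-m')$ has $\sigma$-derivative between $1/2$ and $2$ and bounded higher derivatives. Two integrations by parts give
$$\Big|\int b_m\overline{b_{m'}}\,e^{i\phi(k,m)-i\phi(k,m')}d\sigma\Big|\leq\frac{C\|b_m\|_{C^2}\|b_{m'}\|_{C^2}}{1+|m-m'|^2}.$$
Since the frequencies are separated, Schur's test yields (\ref{bessel}).

\vskip2mm\noindent
(B) We prove (\ref{avg}). For a fixed vector $f$ the spectral theorem gives
$$\eta\int_I\|(H-k^2-i\eta)^{-1}f\|^2dk\leq\frac\pi2\|f\|^2,$$
because $k\geq1$ on $I$. Divide $I$ into intervals $I'$ of length between $1/(2L)$ and $1/L$. On such an interval, with left end $k'$, write $e_k=\sum_{j\geq0}f_j\cos(\pi j(k-k')/|I'|)$. By the Schwarz inequality and Parseval's identity,
$$\Big(\sum_j\|f_j\|\Big)^2\leq C\sum_j(1+j^2)\|f_j\|^2\leq C\int_{I'}\big(L\|e_k\|^2+L^{-1}\|\partial_ke_k\|^2\big)dk.$$
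By the triangle inequality, the contribution of $I'$ to the square of the left side of (\ref{avg}) is at most $\frac\pi2(\sum_j\|f_j\|)^2$. Summation over $I'$ finishes the proof.

\end{document}
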